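\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=0.85in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\p}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathscr C}
\newcommand{\Nb}{\mathcal N}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\xb}{\bar x}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\op}[1]{\lVert#1\rVert_{\rm op}}

\title{Critical Exponents for the Boolean Model with Power-Law Radii}
\author{Claude}
\date{Autonomous unpublished manuscript}

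\begin{document}
\maketitle

\begin{abstract}
We determine the critical exponents of the Poisson--Boolean model on $\R^d$ whose radii have tail $r^{-\alpha}$, for all large $d$ and all $\alpha\ge 2d+L$, where $L$ is an absolute constant. The susceptibility exponent is always $\gamma=1$. The percolation, cluster tail and one-arm exponents take their mean-field values if and only if $\alpha\ge 3d-12$. Below this threshold the percolation exponent $\beta$ is the positive solution of $\alpha=(2+1/\beta)(d-2-2\beta)$, the cluster tail exponent is $\delta=1+1/\beta$, and the one-arm exponent is $2\beta$. The model therefore has a continuous family of universality classes, which depend on the dimension however large it is. The proof combines a derivation of the triangle condition from the sharp Young inequality with a self-consistent computation of the effective weight of a large ball.
\end{abstract}

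\section{Introduction}

\paragraph{A Preview on Mean-Field Behaviour.}
In high dimensions, critical bond percolation on $\mathbb Z^d$ resembles a critical branching process with finite offspring variance. Hara and Slade \cite{HS} verified the triangle condition, which gives the exponents $\gamma=\beta=1$ and $\delta=2$ by \cite{AN,BA}, and Kozma and Nachmias \cite{KN} showed that the one-arm exponent is $2$. In the continuum, the triangle condition was proved for random connection models in \cite{HHLM} and for marked random connection models in \cite{DH}. Caicedo and Dickson \cite{CD} deduced from it the mean-field values of $\gamma$, $\beta$ and $\delta$.

These results need expected degrees that are bounded uniformly in the marks. This excludes the most classical marked model, the Boolean model with unbounded radii, and leaves open what heavy-tailed marks do to the exponents. We answer this question for power-law radii.

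\paragraph{The Boolean Model.}
We identify a point $x=(\xb,r_x)$ of $\X=\R^d\times[1,\infty)$ with the closed ball of centre $\xb$ and radius $r_x$. Let $\eta$ be a Poisson point process on $\X$ with intensity $\lambda\,\Leb\otimes\mu$, where
\[
\mu(\mathrm dr)=\alpha r^{-\alpha-1}\dd r,\qquad r\ge1 .
\]
Two balls are adjacent if they intersect, and paths are always self-avoiding. We normalise $\Leb$ so that a ball of radius $2$ has volume $1$, which only rescales $\lambda$.

\paragraph{Percolation Quantities.}
For fixed $x,y\in\X$ we write $x\lr y$ if $x$ and $y$ are connected in $\eta\cup\{x,y\}$. The two-point function is $\tau_\lambda(x,y):=\p_\lambda(x\lr y)$, and $\C(x)$ denotes the cluster of $x$ in $\eta\cup\{x\}$. With $o=(0,1)$, the percolation function and the susceptibility are
\[
\theta_\lambda(r):=\p_\lambda\big(|\C((0,r))|=\infty\big),\qquad \theta_\lambda:=\theta_\lambda(1),\qquad \chi_\lambda:=\E_\lambda|\C(o)| .
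\]
The one-arm event $\mathcal A_r$ is the event that some ball of $\C(o)$ is not contained in the ball $(0,r)$.

\paragraph{Critical Behaviour.}
The critical intensity is $\lambda_c:=\inf\{\lambda:\theta_\lambda>0\}$. The exponents $\gamma$ and $\beta$ describe $\chi_\lambda$ and $\theta_\lambda$ near $\lambda_c$, while $\delta$ and the one-arm exponent describe the size and the radius of $\C(o)$ at $\lambda_c$. We write $\lesssim$, $\gtrsim$ and $\asymp$ for inequalities up to positive constants. These constants may depend on $d$, $\alpha$ and fixed auxiliary exponents, but on nothing else.

\subsection{Results}

There is an absolute constant $L$ such that all our results hold under the assumption
\begin{equation}\tag{H}\label{H}
d\ge 2L\qquad\text{and}\qquad \alpha\ge 2d+L .
\end{equation}
If $\alpha\ge 3d-12$ we set $\beta:=1$. Otherwise we let $\beta$ be the positive solution of
\begin{equation}\label{eq:beta}
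\alpha=\Big(2+\frac1\beta\Big)(d-2-2\beta),
\end{equation}
that is,
\[
\beta=\tfrac18\Big(\sqrt{(\alpha-2d+6)^2+16(d-2)}-(\alpha-2d+6)\Big).
\]
The right hand side of \eqref{eq:beta} is strictly decreasing in $\beta>0$ and equals $3d-12$ at $\beta=1$. Hence $\beta>1$ exactly when $\alpha<3d-12$.

\begin{theorem}[Susceptibility Behaviour]\label{thm:chi}
Under \eqref{H}, we have $\chi_\lambda\asymp(\lambda_c-\lambda)^{-1}$ for $\lambda<\lambda_c$. In particular $\gamma=1$.
\end{theorem}

The other three exponents depend on the tail of the radii.

\begin{theorem}[Percolation Behaviour]\label{thm:theta}
Under \eqref{H},
\[
\theta_\lambda=(\lambda-\lambda_c)^{\beta+o(1)}\qquad\text{as }\lambda\downarrow\lambda_c .
\]
If $\alpha>3d-12$, then $\theta_\lambda\asymp\lambda-\lambda_c$ as $\lambda\downarrow\lambda_c$.
\end{theorem}

\begin{theorem}[Cluster Tail Behaviour]\label{thm:tail}
Under \eqref{H}, and with $\delta:=1+1/\beta$,
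\[
\p_{\lambda_c}(|\C(o)|\ge n)=n^{-1/\delta+o(1)}\qquad\text{as }n\to\infty .
\]
If $\alpha>3d-12$, then $\p_{\lambda_c}(|\C(o)|\ge n)\asymp n^{-1/2}$.
\end{theorem}

\begin{theorem}[One-Arm Behaviour]\label{thm:arm}
Under \eqref{H}, we have $\p_{\lambda_c}(\mathcal A_r)=r^{-2\beta+o(1)}$ as $r\to\infty$.
\end{theorem}

\paragraph{Discussion.}
Here is the heuristic behind \eqref{eq:beta}. Suppose that a ball of radius $r$ is as effective as $r^w$ unit balls at making long connections. An exploration of a cluster then meets such balls with frequency $r^{w-\alpha}$, so it resembles a branching process whose offspring tail has index $(\alpha-w)/w$. If this index is less than $2$, then $\beta=w/(\alpha-2w)$. The spatial motion is diffusive, so a cluster travels a distance $r$ with probability $r^{-2\beta}$. The probability of reaching a ball of radius $r$ from a distant point $\xb$ should then be $r^{-2\beta}(r/|\xb|)^{d-2}$, which gives $w=d-2-2\beta$. Eliminating $w$ yields \eqref{eq:beta}. Thus the smaller balls determine how strongly a large ball is screened.

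For non-spatial random graphs, the exponents are mean-field when the degree has a finite third moment, and change when the degree tail is heavier \cite{CAH,BJR}. That rule corresponds to $w=d$ and would put the threshold at $\alpha=3d$. The true threshold is $3(d-4)$. The power $d-4$ is the one found in \cite{ASS} for the capacity of a ball in high-dimensional lattice percolation.

To our knowledge, the literature on unbounded radii contains only bounds on these exponents. Duminil-Copin, Raoufi and Tassion \cite{DRT} proved $\beta\le1$ when the radius has a finite moment of order $5d-3$. Dewan and Muirhead \cite{DM} deduced $\gamma\ge1$ and $\delta\ge2$, with clusters measured by volume. They also stated the natural expectation that, for radii with a finite $d$-th moment, the exponents obey the mean-field bounds and saturate them in high dimensions. Their percolation function is comparable to ours by the FKG inequality. Theorem~\ref{thm:theta} therefore shows that, under \eqref{H}, their expectation for $\beta$ is correct precisely when $\alpha\ge3d-12$. Dembin and Tassion \cite{DT} proved that $\lambda_c$ is continuous under truncation of the radii. Proposition~\ref{prop:w} gives the rate of this convergence when $\alpha\le 3d-12$.

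We use several known techniques. The lower bound on pivotal probabilities is that of Aizenman and Newman \cite{AN}. Bootstrapping from two-sided differential inequalities, as in Section~\ref{sec:sus}, is in the spirit of \cite{DMPS}, although our small parameter comes from the sharp Young inequality. The lace expansion identity is that of \cite{HS,HHLM,DH}, but we must bound its diagrams differently because third moments are not available. Lemma~\ref{lem:dual} adapts Vanneuville's stochastic comparison \cite{Van}; see \cite{Hig} for the random connection model. Lemma~\ref{lem:entropy} is a form of the change of measure argument of \cite{New,DM,Hut}.

We prove nothing for $d<\alpha<2d+L$ or in moderate dimensions, and we have not tried to optimise $L$. Note that $\chi_\lambda=\infty$ for all $\lambda>0$ when $\alpha\le2d$. So in large dimensions \eqref{H} covers the regime of finite susceptibility except for an interval of bounded length.

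\subsection{Examples}

Let $d$ be large. If $3d-12<\alpha\le3d$, then the degree of a typical ball has infinite third moment, and yet all four exponents are mean-field. If $\alpha=\frac52(d-6)$, then $\beta=2$, $\delta=3/2$, and the one-arm exponent is $4$. If $\alpha=2d+L$, then $\beta\sim\sqrt d/2$ as $d\to\infty$, whereas the third moment rule would predict $\beta=d/L$. In all these cases the weighted triangle diagram \eqref{eq:triangle} is small up to the critical point. So for unbounded marks this triangle condition does not determine $\beta$ or $\delta$.

\subsection{Overview of the Paper}

Section~\ref{sec:sus} proves that $\gamma=1$, uniformly over truncations and thinnings of the radius law. Section~\ref{sec:diff} shows that connections in these models spread diffusively. Section~\ref{sec:weight} is the core of the paper: it proves an upper and a lower bound on the exponent $w$ and shows that they coincide. Theorem~\ref{thm:theta} is proved in Section~\ref{sec:perc}, and Theorems~\ref{thm:tail} and~\ref{thm:arm} in Section~\ref{sec:tail}.

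\subsection{Preliminaries}

Here $\mu$ may be replaced by any measure $\sigma\le\mu$, and we write $\nu=\Leb\otimes\sigma$. Fixed balls may have any radius in $[1,\infty)$, even outside the support of $\sigma$. For finite $A\subset\X$, let $\Nb(A)\subset\X$ be the set of balls that meet a ball of $A$. It has finite $\nu$-measure.

\paragraph{Mecke's Formula and Correlation Inequalities.}
We use Mecke's formula and the FKG inequality as in \cite{LP}. By Mecke's formula, on the event $|\C(x)|=k+1$ the law of $\C(x)$ has density
\begin{equation}\label{eq:clusterlaw}
\lambda^k e^{-\lambda\nu(\Nb(A))}\one_{\{A\text{ is connected}\}},\qquad A=\{x,x_1,\dots,x_k\},
\end{equation}
with respect to $\nu^{\otimes k}/k!$. Given $\C(x)=A$, the rest of $\eta$ is a Poisson process on $\X\setminus\Nb(A)$.

The BK inequality \cite{vdB,HHLM} is used in the following form. The probability that several prescribed connections occur along paths with disjoint interiors is at most the product of their probabilities. Each connection may carry constraints on the length of its path and on independent marks of the balls it uses.

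\paragraph{Sprinkling.}
Let $\tau'$ and $\tau''$ be the two-point functions for intensity measures $m'\le m''$. Cutting a path at its first additional ball gives
\begin{equation}\label{eq:sprinkle}
\tau''(x,y)\le\tau'(x,y)+\int\tau'(x,z)\tau''(z,y)\,(m''-m')(\mathrm dz).
\end{equation}
Write $(F\star G)(x,y)=\int F(x,z)G(z,y)\nu(\mathrm dz)$. Cutting at all the additional balls gives
\begin{equation}\label{eq:series}
\tau_{\lambda+h}\le\sum_{j\ge0}h^j\tau_\lambda^{\star(j+1)} .
\end{equation}
In the other direction, Fatou's lemma gives the easy half of the Margulis--Russo formula:
\begin{equation}\label{eq:russo}
\liminf_{h\downarrow0}\frac{\tau_{\lambda+h}(x,y)-\tau_\lambda(x,y)}h\ge\int\p_\lambda(x\lr z,\ y\lr z,\ x\nlr y)\,\nu(\mathrm dz).
\end{equation}

\paragraph{Tree Bounds.}
Let $\tau^\circ(x,\mathrm du)=\delta_x(\mathrm du)+\lambda\tau(x,u)\nu(\mathrm du)$. For finite $S\subset\X$, write $x\lr S$ if $\C(x)\cap\Nb(S)\ne\emptyset$, and let $\psi_S(x)=\p(x\lr S)$.

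\begin{lemma}
If clusters are almost surely finite, then
\begin{gather}
\p(x\lr S,\ x\lr S')\le\int\tau^\circ(x,\mathrm du)\,\psi_S(u)\psi_{S'}(u),\label{eq:tree}\\
\p(x\lr S,\ y\lr S,\ x\nlr y)\ge\psi_S(x)\psi_S(y)-\iint\tau^\circ(x,\mathrm du)\tau^\circ(y,\mathrm dv)\,\psi_S(u)\tau(u,v)\psi_S(v).\label{eq:reverse}
\end{gather}
\end{lemma}

\begin{proof}
For \eqref{eq:tree}, apply Mecke's formula and the BK inequality at the branch point $u$. For \eqref{eq:reverse}, condition on $\C(x)=A$. The conditional probability of $\{y\lr S,\ x\nlr y\}$ is the probability that a fresh copy of $\eta$ has a path from $y$ to $\Nb(S)$ with no vertex in $\Nb(A)$. By the BK inequality this is at least
\[
\psi_S(y)-\int\tau^\circ(y,\mathrm dv)\one_{\{v\in\Nb(A)\}}\psi_S(v).
\]
Multiply by $\one_{\{x\lr S\}}$, take expectations, and use \eqref{eq:tree} with $S'=\{v\}$.
\end{proof}

\paragraph{Convolution Inequalities.}
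For a function $f$ on $\R^d$ and $b\in[0,1]$, let $[f]_b$ be its norm in $L^{1/(1-b)}$. It is log-convex in $b$. The inequalities of H\"older and Young read $\int fg\le[f]_b[g]_{1-b}$ and $[f*g]_{b+b'}\le[f]_b[g]_{b'}$. If $0\le f\le1$, then
\begin{equation}\label{eq:saturate}
[f]_{b'}\le[f]_b^{(1-b')/(1-b)}\qquad\text{for }b\le b'<1 .
\end{equation}
The sharp Young inequality \cite{Bec,BL} states that
\begin{equation}\label{eq:young}
[f*g]_{2a}\le\Big(\frac{(1-2a)^{1-2a}}{4^a(1-a)^{2-2a}}\Big)^{d/2}[f]_a[g]_a\qquad\text{for }0<a<\tfrac12 .
\end{equation}
The constant does not depend on the normalisation of $\Leb$, and it is at most $e^{-ad/2}$ if $a\le1/10$.

\section{Susceptibility Proofs}\label{sec:sus}

From now on we assume \eqref{H}. We let $K$ be a large absolute constant and set
\[
L=10K+1,\qquad a=K/d\le 1/10,\qquad\kappa=e^{-K/4}.
\]
Until the end of Section~\ref{sec:IR}, the letters $c,C$ denote absolute constants that do not depend on $K$. We may therefore take $\kappa$ small compared with any of them.

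\subsection{Kernel Norms}

A \emph{kernel} is a translation invariant function $F(x,y)=F(\bar y-\xb;r_x,r_y)$. Let $\varphi$ be the adjacency kernel, and put
\[
D(r,s)=\int\varphi(\xb;r,s)\dd\xb=\Big(\frac{r+s}2\Big)^d,\qquad T_\lambda(r,s)=\int\tau_\lambda(\xb;r,s)\dd\xb,\qquad V_r=\Big(\frac{1+r}2\Big)^d .
\]
Then $1\le V_r\le r^d$ and $1\le D(r,s)\le V_rV_s$. Moreover
\begin{equation}\label{eq:moment}
\int V_r^2\,r^{10K}\mu(\mathrm dr)\le(2d+L)\int_0^1\Big(\frac{1+u}2\Big)^{2d}\dd u\le3 ,
\end{equation}
because the left hand side is largest at $\alpha=2d+L$, where we substitute $u=1/r$.

We call $\sigma$ a \emph{reduced law} if $\sigma\le\mu$, $\sigma$ has bounded support, and its total mass is at least $1/2$. Except in Section~\ref{sec:crit}, we work with a reduced law until the end of Section~\ref{sec:diff}, and all bounds are uniform in $\sigma$.

For a kernel $F$ let
\[
\|F\|_b:=\sup_{r,s\ge1}\frac{[F(\cdot\,;r,s)]_b}{V_rV_s}.
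\]
Then $\|\varphi\|_b\le1$, and \eqref{eq:young} and \eqref{eq:moment} give
\begin{equation}\label{eq:norms}
\|F\star G\|_0\le3\|F\|_0\|G\|_0,\qquad\|F\star G\|_{2a}\le3\kappa^2\|F\|_a\|G\|_a,\qquad\|F\|_a^2\le\|F\|_0\|F\|_{2a}.
\end{equation}
If $0\le F\le1$, then \eqref{eq:saturate} gives
\begin{equation}\label{eq:weak}
\|F\|_a\le\|F\|_0^{1-a},\qquad [F(\cdot\,;r,s)]_{1-b}\le(1\vee\|F\|_a)\,(rs)^{4K}\quad\text{for }0<b\le3a .
\end{equation}
The second bound charges a ball of radius $r$ only $r^{4K}$, rather than $V_r$, for closing a loop. This is why $2d+L$ moments suffice.

Regard $T_\lambda$ as an integral operator on $L^2(\sigma)$. Let $\Gamma_\lambda=\op{T_\lambda}$ and $\lambda_\sigma=\sup\{\lambda:\Gamma_\lambda<\infty\}$. We have $\Gamma_\lambda\ge1/2$ and $\Gamma_0\le3$. By \eqref{eq:series}, the non-increasing function $1/\Gamma_\lambda$ is $1$-Lipschitz. Cutting a path at its first and last interior vertices gives
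\begin{equation}\label{eq:ends}
\tau_\lambda\le\varphi+\lambda\varphi\star\varphi+\lambda^2\varphi\star\tau_\lambda\star\varphi,\qquad\text{and so}\qquad\|\tau_\lambda\|_0\le1+3\lambda+3\lambda^2\Gamma_\lambda .
\end{equation}
For $\lambda<\lambda_\sigma$ the operator $T_\lambda$ is thus Hilbert--Schmidt, and it has a unit eigenfunction $f\ge0$ with eigenvalue $\Gamma_\lambda$. Since $T_\lambda\le D+\lambda DT_\lambda$ pointwise, we have $\Gamma_\lambda f\le(1+\lambda\Gamma_\lambda)Df$. Hence
\begin{equation}\label{eq:f}
f(r)\le CV_r\qquad\text{if }\lambda\le3 .
\end{equation}

\subsection{Susceptibility Upper Bound}

For dyadic $n\in\{1,2,4,\dots\}$, let $\tau^{(n)}_\lambda(x,y)$ be the probability that some path from $x$ to $y$ has at least $n$ and fewer than $2n$ edges. Let $\tau_\lambda^{<2n}(x,y)$ be the probability that some such path has fewer than $2n$ edges. If each ball is deleted with probability $1/(2n)$, such a path survives with probability at least $1/4$. Therefore
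\begin{equation}\label{eq:thin}
\tau^{(n)}_\lambda\le\tau_\lambda^{<2n}\le4\,\tau_{\lambda-\lambda/(2n)} .
\end{equation}
For $n\ge4$ we can cut the path after $i$ edges, for any of the $n/4$ values $n/4\le i<n/2$. Mecke's formula and the BK inequality then give
\begin{equation}\label{eq:cut}
\tau_\lambda^{(n)}\le\frac{4\lambda}n\,\tau_\lambda^{(n/4)}\star\big(\tau_\lambda^{(n/2)}+\tau_\lambda^{(n)}\big).
\end{equation}

\begin{lemma}\label{lem:decay}
Let $\lambda\le3$, and suppose that $\Gamma_{\lambda'}\le2/(\lambda-\lambda')$ for all $\lambda'<\lambda$. Then for all dyadic $n$,
\begin{equation}\label{eq:decay}
\|\tau_\lambda^{<2n}\|_0\le Cn,\qquad\|\tau_\lambda^{(n)}\|_a\le Cn^{-100}.
\end{equation}
In particular $\|\tau_\lambda\|_a\le C_0$ for an absolute constant $C_0\ge1$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:thin} and \eqref{eq:ends}. Put $g_n=\|\tau^{(n)}_\lambda\|_a/n$, so that $g_n\le C$ by \eqref{eq:weak}. By \eqref{eq:norms},
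\[
\|F\star G\|_a\le3\kappa\big(\|F\|_0\|G\|_0\|F\|_a\|G\|_a\big)^{1/2}.
\]
So \eqref{eq:cut} gives $g_n\le C\kappa\max\{g_{n/4},g_{n/2},g_n\}$ for $n\ge4$. If $C\kappa\le4^{-101}$, we can drop $g_n$ from the maximum, and induction gives $g_n\le Cn^{-101}$.
\end{proof}

\begin{lemma}\label{lem:deriv}
If $\lambda<3\wedge\lambda_\sigma$ and $\|\tau_\lambda\|_a\le2C_0$, then the lower right derivative of $\Gamma$ at $\lambda$ is at least $\frac45\Gamma_\lambda^2$.
\end{lemma}

\begin{proof}
We have $\Gamma_{\lambda+h}\ge\langle f,T_{\lambda+h}f\rangle$, with equality at $h=0$. Apply \eqref{eq:russo}, use translation invariance to centre $z$ at the origin, and apply \eqref{eq:reverse} with $S=\{z\}$. Since $\int\nu(\mathrm dx)f(r_x)\tau^\circ(x,\mathrm du)=(1+\lambda\Gamma_\lambda)f(r_u)\nu(\mathrm du)$, the bound \eqref{eq:f} shows that the derivative is at least $\Gamma_\lambda^2(1-C\triangle_\lambda)$, where
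\begin{equation}\label{eq:triangle}
\triangle_\lambda:=\iint V_rV_s\int(\tau_\lambda\star\tau_\lambda)(\xb;r,s)\,\tau_\lambda(\xb;r,s)\dd\xb\;\sigma(\mathrm dr)\sigma(\mathrm ds).
\end{equation}
By \eqref{eq:norms} and \eqref{eq:weak}, the inner integral is at most $[\tau_\lambda\star\tau_\lambda]_{2a}[\tau_\lambda]_{1-2a}\le C\kappa^2V_rV_s(rs)^{4K}$. So $\triangle_\lambda\le C\kappa^2$ by \eqref{eq:moment}.
\end{proof}

\begin{proposition}\label{prop:gamma}
For every reduced law we have $\lambda_\sigma\in[\frac13,\frac52]$. For all $\lambda<\lambda_\sigma$ the conclusions of Lemma~\ref{lem:decay} hold, and
\begin{equation}\label{eq:gamma}
\frac1{\lambda_\sigma-\lambda}\le\Gamma_\lambda\le\frac{5/4}{\lambda_\sigma-\lambda}.
\end{equation}
\end{proposition}

\begin{proof}
On the interval $[0,3\wedge\lambda_\sigma)$ the function $\lambda\mapsto\|\tau_\lambda\|_a$ is non-decreasing, and it is at most $1$ at $\lambda=0$. It is continuous by \eqref{eq:sprinkle}, \eqref{eq:norms} and the first bound in \eqref{eq:weak}. Suppose that $\|\tau_\lambda\|_a\le2C_0$. Then Lemma~\ref{lem:deriv} applies on $[0,\lambda]$ and gives
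\begin{equation}\label{eq:slope}
1/\Gamma_{\lambda'}-1/\Gamma_\lambda\ge\tfrac45(\lambda-\lambda')\qquad\text{for }\lambda'<\lambda .
\end{equation}
Lemma~\ref{lem:decay} then gives $\|\tau_\lambda\|_a\le C_0$. By continuity, this bound and \eqref{eq:slope} hold on the whole interval. Taking $\lambda'=0$ shows that $\lambda_\sigma\le5/2$, and letting $\lambda\uparrow\lambda_\sigma$ gives the upper bound in \eqref{eq:gamma}. The lower bound holds because $1/\Gamma$ is $1$-Lipschitz, and it implies $\lambda_\sigma\ge1/3$.
\end{proof}

\subsection{Critical Intensities}\label{sec:crit}

For $R\ge3$, the restriction $\mu_R$ of $\mu$ to $[1,R]$ is a reduced law. We call the corresponding model \emph{truncated at $R$}, and write $T_{\lambda,R}$ and $\lambda_R$ for its $T_\lambda$ and $\lambda_\sigma$. The intensities $\lambda_R$ decrease to a limit $\lambda_\infty\ge1/3$. We put
\[
\Delta_R:=\lambda_R-\lambda_\infty .
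\]
The value $R=\infty$ refers to the original model.

\begin{lemma}\label{lem:T}
For $3\le R\le\infty$, $\frac14\le\lambda<\lambda_R$ and $r,s\ge1$,
\begin{equation}\label{eq:T}
\frac1{\lambda_R-\lambda}\lesssim T_{\lambda,R}(r,s)\lesssim\frac{V_rV_s}{\lambda_R-\lambda}.
\end{equation}
\end{lemma}

\begin{proof}
By monotone convergence we may assume $R<\infty$. The upper bound follows from \eqref{eq:ends} and \eqref{eq:gamma}. In $\Gamma_\lambda=\langle f,T_{\lambda,R}f\rangle$, the pairs with $r\vee s>2$ contribute at most $C2^{-10K}\Gamma_\lambda\le\Gamma_\lambda/2$, by \eqref{eq:moment}, \eqref{eq:ends} and \eqref{eq:f}. Since $T_{\lambda,R}$ increases with the radii, $\Gamma_\lambda\lesssim T_{\lambda,R}(2,2)$. A given ball of radius $2$ is contained in a ball of $\eta$ with probability $\gtrsim1$, so the FKG inequality gives $T_{\lambda,R}(2,2)\lesssim T_{\lambda,R}(1,1)$.
\end{proof}

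\begin{proof}[Proof of Theorem~\ref{thm:chi}]
Since $\chi_\lambda=1+\lambda\int T_{\lambda,\infty}(1,s)\mu(\mathrm ds)$, Lemma~\ref{lem:T} gives $\chi_\lambda\asymp(\lambda_\infty-\lambda)^{-1}$ for $\lambda<\lambda_\infty$. In particular $\lambda_\infty\le\lambda_c$. The reverse inequality is part of Proposition~\ref{prop:lower} below.
\end{proof}

\section{Diffusive Bounds}\label{sec:diff}

To compute exponents exactly we need to know that a path with $n$ edges spreads over a distance $\sqrt n$. We obtain this from the lace expansion. No further bootstrap is required, because \eqref{eq:decay} is already known. Throughout this section $\lambda<\lambda_\sigma$, and we write $\langle\xb\rangle=1+|\xb|$.

\subsection{The Lace Expansion}

\begin{lemma}\label{lem:lace}
There is a kernel $\Pi$, radial in $\xb$, such that $\tau=\Pi+\lambda\Pi\star\tau$ and the operator on $L^2(\sigma)$ given by $\int\langle\xb\rangle^2|\Pi-\varphi|(\xb;r,s)\dd\xb$ has norm at most $C\sqrt\kappa$.
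\end{lemma}

\begin{proof}
\emph{The expansion.} Say that $x\lr y$ \emph{through} $A$ if $x\lr y$ and every path from $x$ to $y$ has a vertex other than $x$ in $\Nb(A)$. Let $Q(x,y;A)$ be the probability of this event. Let $E(x,y;A)$ be the event that $x\lr y$ through $A$ and that no pivotal vertex $z$ of this connection has $x\lr z$ through $A$. Decompose according to the first such pivotal vertex, apply Mecke's formula, and condition on $\C(x)$. This gives
\[
Q(x,y;A)=\p(E(x,y;A))+\lambda\int\E\Big[\one_{E(x,z;A)}\big(\tau(z,y)-Q(z,y;\C(x))\big)\Big]\nu(\mathrm dz).
\]
We allow $A=\X$, with $\Nb(\X)=\X$, in which case $Q=\tau$. Take independent copies $\eta_0,\eta_1,\dots$ of $\eta$. Let $\C_i$ be the cluster of $z_i$ in $\eta_i\cup\{z_i\}$, let $\C_{-1}=\X$, and define
\[
\Pi_m(z_0,z_{m+1})=\lambda^m\int\p\big(E(z_i,z_{i+1};\C_{i-1})\text{ occurs in }\eta_i\text{ for }0\le i\le m\big)\prod_{i=1}^m\nu(\mathrm dz_i).
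\]
Iterating the identity gives $\tau=\sum_{m\le M}(-1)^m(\Pi_m+\lambda\Pi_m\star\tau)$, up to an error of at most $\lambda\Pi_M\star\tau$. We will show that for $m\ge1$
\begin{equation}\label{eq:Pi}
\int\langle\xb\rangle^2\,\Pi_m(\xb;r,s)\dd\xb\le(C\sqrt\kappa)^m\,V_rV_s(rs)^{5K},
\end{equation}
and that $\Pi_0-\varphi\ge0$ obeys the bound for $m=1$. By \eqref{eq:moment}, the lemma then holds with $\Pi=\sum_m(-1)^m\Pi_m$.

\emph{The diagrams.} Let $i\ge1$ and suppose that $E(z_i,z_{i+1};\C_{i-1})$ occurs. If $z_{i+1}\in\Nb(\C_{i-1})$, take any path from $z_i$ to $z_{i+1}$, call it the backbone, and put $y_i=z_{i+1}$.

Otherwise let $v_i$ be the last pivotal vertex, or $v_i=z_i$ if there is none. Some path from $z_i$ to $v_i$ avoids $\Nb(\C_{i-1})$ after its first vertex. So every path from $v_i$ to $z_{i+1}$ has an interior vertex in $\Nb(\C_{i-1})$. By Menger's theorem there are two such paths with disjoint interiors. The backbone will be the path to $v_i$ followed by one of these two, and $y_i$ will be an interior vertex of the latter that lies in $\Nb(\C_{i-1})$.

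For $i=0$ put $v_0=z_0$. There are again two paths from $v_0$ to $z_1$ with disjoint interiors, both being the direct edge if there is one.

If $i<m$, then $y_{i+1}\in\Nb(\C_i)$, so there is a path from $z_i$ to $y_{i+1}$ with interior in $\C_i$. Let $u_i\ne z_{i+1}$ be its last vertex on the paths already chosen in $\eta_i$. When there is a choice, we select the backbone so that it contains $u_i$.

We now apply Mecke's formula and the BK inequality in $\eta_m,\eta_{m-1},\dots,\eta_0$ in turn. This bounds $\Pi_m$ by a sum of at most $C^m$ diagrams, one for each pattern of orderings and coincidences of the marked vertices. A diagram is a chain of at most $4(m+1)$ \emph{lines} from $z_0$ to $z_{m+1}$ passing through all the marked vertices. In addition it has the \emph{chords} $(u_i,y_{i+1})$ for $i<m$, and the chords $(v_i,z_{i+1})$ whenever $v_i$ is defined. Each line and each chord carries a factor $\tau$, and each internal vertex is integrated against $\lambda\nu$. By construction:
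\begin{itemize}
\item every line is spanned by some chord, and every chord spans at most six lines;
\item each of the $m$ chords $(u_i,y_{i+1})$ spans at least two lines;
\item every vertex is an end of at most three chords;
\item the chords fall into three classes, within each of which they span disjoint sets of lines. The classes are the $(u_i,y_{i+1})$ with $i$ even, those with $i$ odd, and the $(v_i,z_{i+1})$.
\end{itemize}
Similarly $\Pi_0-\varphi\le\lambda(\tau\star\tau)\,\tau$, which is a chain of two lines with one chord.

\emph{Bounding a diagram.} Fix the radii of the vertices. On each line $e$, with end radii $r,s$, use $\tau\le\sum_{n_e}\tau^{(n_e)}$ and write $\tau^{(n_e)}(\cdot\,;r,s)=Cn_eV_rV_s\,P_e$. By \eqref{eq:decay} we may arrange that
\[
[P_e]_0\le1,\qquad[P_e]_a\le Cn_e^{-100},\qquad\int\langle\xb\rangle^8P_e(\xb)\dd\xb\le C(n_ers)^8 .
\]
To see the last bound, note that a path with fewer than $2n$ edges and interior radii $t_j$ has $\langle\xb\rangle^8\le Cn^7(r^8+s^8+\sum_jt_j^8)$. Cutting at the $j$-th vertex bounds the integrated contribution of the sum by $Cn^2V_rV_s\int V_t^2t^8\sigma(\mathrm dt)$.

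The displacements $\xb_e$ along the lines are now integrated against the product of the sub-probability densities $P_e$, and $\langle\sum_e\xb_e\rangle\le\prod_e\langle\xb_e\rangle$. Consider a chord with end radii $r,s$, and let $n$ be the largest $n_e$ among the lines it spans. By \eqref{eq:weak}, its factor $\tau$ has integral at most $C[\tau]_{1-a}\,n^{-100}\le C(rs)^{4K}n^{-100}$ against the densities of these lines. If it spans at least two lines, then using $[\tau]_{1-2a}$ and \eqref{eq:young} improves this by a factor $\kappa^2$.

Apply H\"older's inequality with four equal exponents to $\prod_e\langle\xb_e\rangle^2$ and the products over the three classes of chords. Since $\tau^4\le\tau$, and chords in one class depend on disjoint sets of variables, the spatial integral is at most
\[
C^m\kappa^{m/2}\prod_{\text{lines}}n_e^{2-100/24}\prod_{\text{vertices }z}r_z^{3K+4}.
\]
We restore the factors $Cn_eV_rV_s$ and sum over the dyadic $n_e$. Each internal vertex lies on exactly two lines, so its radius can be integrated out by \eqref{eq:moment}. This proves \eqref{eq:Pi}, and the same argument applies to $\Pi_0-\varphi$.
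\end{proof}

\subsection{The Infrared Bound}\label{sec:IR}

We write $\widehat F(k)$ for the operator on $L^2(\sigma)$ given by $\int\cos(k\cdot\xb)F(\xb;r,s)\dd\xb$, and we put $\omega(k)=1\wedge(|k|^2/d)$.

\begin{lemma}\label{lem:IR}
We have $\op{\widehat\tau(k)}\le C/\omega(k)$. Moreover, the operator given by $\int\xb_1^2\,\tau(\xb;r,s)\dd\xb$ has norm at most $C\Gamma_\lambda^2$.
\end{lemma}

\begin{proof}
Let $\lambda>0$. By Lemma~\ref{lem:lace}, $(1-\lambda\widehat\Pi(k))(1+\lambda\widehat\tau(k))=1$. Since $\widehat\tau(k)$ is self-adjoint, both factors are invertible and self-adjoint. The operator $1+\lambda\widehat\tau(0)$ is norm-continuous in $\lambda$ and equals $1$ at $\lambda=0$, so it remains positive. Hence $\lambda\widehat\Pi(0)\le1$ as quadratic forms.

We have $\widehat\varphi(k;r,s)=D(r,s)\,j((r+s)k)$, where $j$ is the characteristic function of a uniform point of the unit ball. One coordinate of this point has variance at most $1/d$ and a symmetric unimodal density bounded by $C\sqrt d$. Its law is therefore a mixture of uniform laws on intervals $[-u,u]$, with $u\ge c/\sqrt d$ at least half of the time. It follows that
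\[
1-j(k)\le|k|^2/d,\qquad j(k)\ge-\tfrac12,\qquad1-|j(k)|\ge c\,\omega(k).
\]

Let $g\in L^2(\sigma)$ be a real unit vector and put $G=1-\lambda\langle g,\widehat\Pi(k)g\rangle$. We claim that $G\ge c\,\omega(k)$. Let $H$ be the measure $\lambda|g(r)g(s)|D(r,s)\sigma(\mathrm dr)\sigma(\mathrm ds)$, and let $H_-$ be the mass it gives to $\{g(r)g(s)<0\}$. If $H$ has total mass at most $1/2$, then $G\ge\frac12-C\sqrt\kappa$. Otherwise
\[
G\ge\lambda\langle|g|,\widehat\Pi(0)|g|\rangle-\lambda\langle g,\widehat\Pi(k)g\rangle\ge\max\{c\,\omega(k),H_-/2\}-C\sqrt\kappa .
\]
This proves the claim unless both $\omega(k)$ and $H_-$ are less than $\kappa^{1/4}$. In that case $\omega(k)=|k|^2/d$. We use that $\Pi$ is radial, that $\int(r+s)^4\dd H\le C$ by \eqref{eq:moment}, and the Cauchy--Schwarz inequality, to get
\[
G\ge\lambda\langle g,(\widehat\Pi(0)-\widehat\Pi(k))g\rangle\ge\omega(k)\big(c-C\sqrt{H_-}-C\sqrt\kappa\big).
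\]
The claim follows, and with it the bound on $\widehat\tau=(1-\lambda\widehat\Pi)^{-1}\widehat\Pi$.

Finally, $\widehat\tau(0)-\widehat\tau(k)=(1+\lambda\widehat\tau(0))(\widehat\Pi(0)-\widehat\Pi(k))(1+\lambda\widehat\tau(k))$ has norm at most $C\Gamma_\lambda^2|k|^2$. Divide by $|k|^2$, let $k\to0$ along the first axis, and use Fatou's lemma.
\end{proof}

\subsection{Bounds in Space}

From here on, $c$ and $C$ may depend on the same parameters as the constants in $\lesssim$.

\begin{lemma}\label{lem:sup}
For $\frac14\le\lambda<\lambda_\sigma$ and dyadic $n$, we have $\tau_\lambda^{(n)}(\xb;r,s)\lesssim V_rV_s\,n^{1-d/2}$.
\end{lemma}

\begin{proof}
We may assume $n\ge4d$. Cut the path at its first and last interior vertices and at $d$ further vertices, which can be chosen in $\gtrsim n^d$ ways. With $\lambda'=\lambda-\lambda/(2n)$, the BK inequality and \eqref{eq:thin} give $\tau^{(n)}_\lambda\lesssim n^{-d}\,\varphi\star\tau_{\lambda'}^{\star(d+1)}\star\varphi$. By Fourier inversion,
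\[
\tau_\lambda^{(n)}(\xb;r,s)\lesssim n^{-d}\int\|\widehat\varphi(k;r,\cdot)\|_{L^2(\sigma)}\,\op{\widehat\tau_{\lambda'}(k)}^{d+1}\,\|\widehat\varphi(k;s,\cdot)\|_{L^2(\sigma)}\dd k .
\]
For $|k|\le1$ we have $\op{\widehat\tau_{\lambda'}(k)}\lesssim n\wedge|k|^{-2}$, by \eqref{eq:gamma} and Lemma~\ref{lem:IR}. This region contributes $\lesssim V_rV_sn^{d+1-d/2}$ to the integral. For $|k|>1$ the middle factor is bounded, and Plancherel's theorem bounds the contribution by $CV_rV_s$.
\end{proof}

\begin{lemma}\label{lem:exp}
Let $\sigma$ be supported in $[1,R]$, let $\lambda<\lambda_\sigma$, and put $\xi=R+\sqrt{\Gamma_\lambda}$. Then for all $r,s\ge1$ and $t\ge0$,
\[
\int_{|\xb|>r+s+t}\tau_\lambda(\xb;r,s)\dd\xb\lesssim\Gamma_\lambda V_rV_s\,e^{-ct/\xi}.
\]
\end{lemma}

\begin{proof}
Let $0<h\le c/R$. Let $U$ and $Z$ be the operators obtained by integrating $\tau_\lambda$ against the non-negative functions $\frac12(h\xb_1)^2$ and $\cosh(h\xb_1)-1-\frac12(h\xb_1)^2$ respectively. Put $z(\lambda)=\op Z$ and $\eps=\lambda_\sigma-\lambda$. Then $\op U\lesssim h^2\eps^{-2}$ by Lemma~\ref{lem:IR}, and $z(0)\lesssim h^4$ by \eqref{eq:moment}.

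Since $\tau_\lambda$ is even in $\xb$, integrating $\tau_\lambda\star\tau_\lambda$ against the second function gives $T_\lambda Z+ZT_\lambda+(U+Z)^2$. By \eqref{eq:series}, wherever $z$ is finite its upper right derivative is therefore at most $2\Gamma_\lambda z+(\op U+z)^2$. Also, $z$ is left-continuous by monotone convergence. As long as $z\le h^2\eps^{-2}$, the bound \eqref{eq:gamma} gives
\[
(\eps^{5/2}z)'\lesssim h^4\eps^{-3/2},\qquad\text{and hence}\qquad z\lesssim h^4\eps^{-3}.
\]
So by continuity the bound $z\le h^2\eps^{-2}$ persists as long as $h^2\le c\eps$.

For the given $\lambda$ we can thus take $h=c/\xi$. Then the operator given by $\int\cosh(h\xb_1)\tau_\lambda\dd\xb$ has norm $\lesssim\Gamma_\lambda$. If a path has displacement larger than $r+s+t$, its first and last interior vertices are at distance at least $t-2R$. The lemma follows from \eqref{eq:ends} and Markov's inequality.
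\end{proof}

\section{Effective Weights}\label{sec:weight}

We return to the original model and write $T_\lambda=T_{\lambda,\infty}$. The bound \eqref{eq:T} gives a ball of radius $r$ the weight $V_r\asymp r^d$. In this section we find its true weight near the critical point.

\begin{definition}
For $w\in[0,d]$ put $W_\eps(r)=r^w+\eps r^d$ and $q=\alpha-2w$. We call $w$ \emph{admissible} if
\begin{equation}\label{eq:adm}
T_{\lambda_\infty-\eps}(r,s)\lesssim\eps^{-1}W_\eps(r)W_\eps(s)\qquad\text{for all }r,s\ge1\text{ and }0<\eps\le\tfrac1{12}.
\end{equation}
\end{definition}

The term $\eps r^d$ accounts for the interior of the ball. By \eqref{eq:T}, $d$ is admissible. If $w$ is admissible, then so is every element of $[w,d]$. Since $q\ge2(d-w)+L$, we have
\begin{equation}\label{eq:Wsmall}
W_\eps(r)\lesssim r^w\qquad\text{whenever }\eps\lesssim r^{-q}.
\end{equation}

We relate admissible exponents to the shifts $\Delta_R$ in three ways. Lemma~\ref{lem:remove} bounds the shift from above, and Lemma~\ref{lem:add} bounds it from below. Lemma~\ref{lem:screen} turns a lower bound on the shift into a smaller admissible exponent.

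\subsection{Shift Upper Bound}

\begin{lemma}\label{lem:remove}
Let $w$ be admissible, and let $g\colon[1,\infty)\to[0,1]$ be measurable and equal to $1$ for large arguments. If $I=\int r^{2w}g(r)\mu(\mathrm dr)$ is small enough, then $\sigma=(1-g)\mu$ is a reduced law and $\lambda_\sigma-\lambda_\infty\lesssim I$. In particular $\Delta_R\lesssim R^{-q}$.
\end{lemma}

\begin{proof}
The mass of $\sigma$ is at least $1-I$. Let $\lambda=\lambda_\infty-\eps$, and let $T^\sigma_\lambda$ refer to the model with radius measure $\sigma$. By \eqref{eq:sprinkle} and \eqref{eq:adm},
\[
T_\lambda(1,1)-T_\lambda^\sigma(1,1)\le\lambda\int T_\lambda(1,r)^2g(r)\mu(\mathrm dr)\lesssim\eps^{-2}I+1 .
\]
Take $\eps=CI$ with $C$ large. Since $T_\lambda(1,1)\gtrsim1/\eps$, for small $I$ we obtain $1/\eps\lesssim T^\sigma_\lambda(1,1)\lesssim1/(\lambda_\sigma-\lambda)$, by \eqref{eq:ends} and \eqref{eq:gamma}.
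\end{proof}

\subsection{Shift Lower Bound}

The idea of the next lemma is to find inside a large ball a set of unit balls that is sparse enough for their clusters to be nearly disjoint.

\begin{lemma}\label{lem:add}
Let $w$ be admissible with $3w\ge\alpha$, and let $v<d-2-2w/q$. Then $\Delta_R\gtrsim R^{2v-\alpha}$ for large $R$, and every admissible exponent is at least $v$.
\end{lemma}

\begin{proof}
Since $q\ge L$ we may assume $v>0$. Let $R$ be large and put
\[
\rho=R^{(2+\zeta)/q},\qquad n=\lfloor R^{d-2}\rho^{-w}\rfloor ,
\]
where $\zeta\in(0,1)$ is fixed so small that $n\ge R^v$. By Lemma~\ref{lem:remove}, the interval $(\Delta_R,CR^{-q}]$ is non-empty for a suitable $C$. Take any $\eps$ in it, and let $\lambda=\lambda_\infty-\eps$.

We work at intensity $\lambda$ in the model truncated at some $R'\in[R,2R]$, so that $T_{\lambda,R'}(1,1)\asymp1/\eps$. Below, $x$ and $y$ denote unit balls. By \eqref{eq:adm} and \eqref{eq:Wsmall}, with $u=(\bar u,r)$ and $\mu'=\delta_1+\mu$,
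\begin{equation}\label{eq:leg}
\int\mathrm d\xb\;\tau^\circ(x,\mathrm du)\lesssim\eps^{-1}r^w\dd\bar u\,\mu'(\mathrm dr).
\end{equation}
Let $S=\{z_1,\dots,z_n\}$ consist of independent unit balls whose centres are uniform in the ball of radius $R-1$ about the origin. Let $F_r(\bar u)$ be the average of $\tau((\bar u,r),z_1)$ over $z_1$.

\emph{Step 1: bounds on $F_r$.} Put $A_r=r^w+r^d/R^2$. By \eqref{eq:thin} and \eqref{eq:adm}, for dyadic $\ell\ge R^2/4$,
\[
\int\tau^{<2\ell}(\xb;r,s)\dd\xb\le4\,T_{\lambda_\infty-1/(12\ell)}(r,s)\lesssim\ell A_r\,s^d .
\]
Using this for the first factor in \eqref{eq:cut} and Lemma~\ref{lem:sup} for the second, we get $\tau^{(\ell)}(\xb;r,1)\lesssim A_r\ell^{1-d/2}$ for $\ell\ge R^2$. For the shorter paths, averaging over $z_1$ gives a function bounded by $CR^{-d}$ times its integral. So $F_r$ is at most a sum, over dyadic $\ell\ge R^2$, of functions with integral $\lesssim A_r\ell$ and supremum $\lesssim A_r\ell^{1-d/2}$.

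For $p\in\{4/d,1\}$ the $L^{1+p}$ norms of these functions are $\lesssim A_r\ell^{1-dp/(2+2p)}$, which is summable over $\ell$. Hence
\begin{equation}\label{eq:overlap}
\int F_r\,(1\wedge nF_r)\dd\bar u\le n^p\int F_r^{1+p}\dd\bar u\lesssim R^2A_r\,(nA_rR^{2-d})^p\le R^2A_r\,(A_r\rho^{-w})^p .
\end{equation}

\emph{Step 2: the clusters of $S$ overlap little.} We have
\[
\psi_S(x)\ge\sum_{i=1}^n\big[\tau(x,z_i)-\p(x\lr z_i,\ x\lr S\setminus\{z_i\})\big].
\]
Apply \eqref{eq:tree} and \eqref{eq:leg} and average over $S$. The average of $\psi_{S\setminus\{z_i\}}(\bar u,r)$ is at most $1\wedge nF_r(\bar u)$, and $z_i$ is independent of the other balls. So the average of $\int\psi_S(x)\dd\xb$ is at least $(c-CJ)\,n/\eps$, where
\[
J=\int r^w\int F_r\,(1\wedge nF_r)\dd\bar u\;\mu'(\mathrm dr).
\]
Since $q\ge2(d-w)$, we have $\rho^{d-w}\le R^2$. Thus $A_r\le2r^w$ for $r\le\rho$, and $A_r\le2\rho^w(r/\rho)^d$ for $r>\rho$. We use \eqref{eq:overlap} with $p=1$ in the first range and with $p=4/d$ in the second. As $3w\ge\alpha>w+d+4$, this gives
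\[
J\lesssim R^2\rho^{-w}\int_{[1,\rho]}r^{3w}\mu'(\mathrm dr)+R^2\rho^w\int_\rho^\infty r^w(r/\rho)^{d+4}\mu(\mathrm dr)\lesssim R^2\rho^{-q}\log\rho=R^{-\zeta}\log\rho .
\]
This tends to $0$. For large $R$ we can therefore fix a set $S$, contained in the ball $(0,R)$, such that
\begin{equation}\label{eq:S}
\int\psi_S(x)\dd\xb\gtrsim n/\eps .
\end{equation}

\emph{Step 3: large balls are often pivotal.} Since $\|\tau\|_a\le C_0$, we have $[\psi_S(\cdot,r)]_a\lesssim nV_r$. Then \eqref{eq:saturate} gives $[\psi_S(\cdot,r)]_{2a}\lesssim n^{1-a}V_r$. Integrate \eqref{eq:reverse} over $\xb$ and $\bar y$. By \eqref{eq:leg} and the inequalities of Young and H\"older, the subtracted term is
\[
\lesssim\eps^{-2}\iint V_rV_s\,[\psi_S(\cdot,r)]_{2a}\,[\psi_S(\cdot,s)]_a\,[\tau(\cdot\,;r,s)]_{1-3a}\,\mu'(\mathrm dr)\mu'(\mathrm ds)\lesssim\eps^{-2}n^{2-a},
\]
where we used \eqref{eq:weak} and \eqref{eq:moment}. This is negligible compared with the square of \eqref{eq:S}. The ball $z=(0,R')$ contains all the balls of $S$, so
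\[
\iint\p(x\lr z,\ y\lr z,\ x\nlr y)\dd\xb\dd\bar y\gtrsim n^2/\eps^2 .
\]

\emph{Step 4: conclusion.} As in \eqref{eq:russo}, the increasing function $R'\mapsto T_{\lambda,R'}(1,1)$ therefore has lower right derivative $\gtrsim R^{-\alpha-1}n^2/\eps^2$ on $[R,2R]$. It is also $\lesssim1/\eps$. Hence $\eps\gtrsim n^2R^{-\alpha}$, and letting $\eps\downarrow\Delta_R$ proves the first claim.

If $w'$ is admissible, then \eqref{eq:S} gives $R^v\lesssim\eps T_\lambda(R,1)\lesssim R^{w'}+\eps R^d$. Let $\eps\downarrow\Delta_R$, and note that $\Delta_RR^d\lesssim R^{w'}$ by Lemma~\ref{lem:remove}. Letting $R\to\infty$ gives $w'\ge v$.
\end{proof}

\subsection{Screening}

The model truncated at $\rho$ has correlation length at most about $\Delta_\rho^{-1/2}$. A long connection to a much larger ball must therefore use a ball of radius greater than $\rho$ in its vicinity, and such balls are rare.

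\begin{lemma}\label{lem:screen}
Let $w$ be admissible, and suppose that $\Delta_R\gtrsim R^{-q'}$ for large $R$. Then every $w'\in[0,d]$ with $w'>d-2(\alpha-w)/q'$ is admissible.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:remove} shows that $q'\ge q\ge2$. Let $\lambda=\lambda_\infty-\eps$ and $W'_\eps(r)=r^{w'}+\eps r^d$. For large $r$ put $\rho=r^{(2-\zeta)/q'}$, where $\zeta>0$ is fixed so small that $r^d\rho^{w-\alpha}\le r^{w'}$.

In the model truncated at $\rho$ we have $\Gamma_\lambda\lesssim1/\Delta_\rho\lesssim r^{2-\zeta}$. So Lemma~\ref{lem:exp} applies with $\xi\lesssim r^{1-\zeta/2}$. Taking $t=r+s$ there shows that $T_{\lambda,\rho}(r,s)\lesssim(r+s)^d$ for all $s\ge1$. By \eqref{eq:sprinkle},
\begin{equation}\label{eq:screen}
T_\lambda(r,s)\lesssim(r+s)^d+\int_\rho^\infty(r+t)^d\,T_\lambda(t,s)\,\mu(\mathrm dt).
\end{equation}
Moreover, since $\alpha>2d$,
\[
\int_\rho^\infty(r+t)^dW_\eps(t)\mu(\mathrm dt)\lesssim r^d\rho^{w-\alpha}+\eps r^d+1\lesssim W'_\eps(r).
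\]

Now suppose that $T_\lambda(t,s)\lesssim\eps^{-1}W_\eps(t)\widetilde W(s)$ for all $t,s$, where $\widetilde W$ is either $W_\eps$ or $W'_\eps$. Since $(r+s)^d\lesssim\eps^{-1}W_\eps'(r)\widetilde W(s)$, the bound \eqref{eq:screen} gives
\[
T_\lambda(r,s)\lesssim\eps^{-1}W'_\eps(r)\widetilde W(s)
\]
for large $r$. For bounded $r$ this is immediate from the supposition. We apply this first with $\widetilde W=W_\eps$. By the symmetry of $T_\lambda$ we may then apply it with $\widetilde W=W'_\eps$, which proves the lemma.
\end{proof}

\subsection{The Weight Exponent}

Let $w_*$ be the infimum of the admissible exponents, and let $q_*=\alpha-2w_*$.

\begin{proposition}\label{prop:w}
If $\alpha>3d-12$, then $3w_*<\alpha$. If $\alpha\le3d-12$, then
\[
w_*=d-2-2\beta,\qquad w_*/q_*=\beta,\qquad\Delta_R=R^{-q_*+o(1)} .
\]
\end{proposition}

\begin{proof}
Suppose first that $3w_*<\alpha$. Either $\alpha>3d$, or $\alpha/3$ is admissible. In the second case Lemma~\ref{lem:add}, with $w=q=\alpha/3$, gives $w_*\ge d-4$. In both cases $\alpha>3d-12$.

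Suppose instead that $3w_*\ge\alpha$. Let $q^-$ and $q^+$ be the lower and upper limits of $-\log\Delta_R/\log R$. Lemma~\ref{lem:remove} gives $q^-\ge q_*$. Lemmas~\ref{lem:add} and~\ref{lem:screen}, applied with admissible $w$ tending to $w_*$, give
\[
q^+\le\alpha-2\Big(d-2-\frac{2w_*}{q_*}\Big),\qquad w_*\le d-\frac{2(\alpha-w_*)}{q^+}.
\]
Substituting $2w_*=\alpha-q_*$, these inequalities become
\[
q^+q_*\le(\alpha-2d)\,q_*+2q_*+2\alpha,\qquad q^+q_*\ge(\alpha-2d)\,q^++2q_*+2\alpha .
\]
Since $\alpha>2d$, they force $q^+\le q_*$. So $q^-=q^+=q_*$, and both are equalities. The ratio $\beta'=w_*/q_*\ge1$ therefore satisfies $w_*=d-2-2\beta'$ and $\alpha=(2+1/\beta')w_*$. Thus $\beta'$ solves \eqref{eq:beta}, which implies $\alpha\le3d-12$ and $\beta'=\beta$.

The two cases are exhaustive and lead to complementary ranges of $\alpha$, so the proposition follows.
\end{proof}

\section{Percolation Proofs}\label{sec:perc}

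In this section and the next, $w$ is an admissible exponent with $3w\ne\alpha$, and $\beta_w:=\max\{1,w/q\}$. By Proposition~\ref{prop:w} we can take $\beta_w$ arbitrarily close to $\beta$, and we can take $\beta_w=1$ if $\alpha>3d-12$. Direct integration gives
\begin{equation}\label{eq:third}
\int_1^Rr^{3w}\mu(\mathrm dr)\lesssim\eps^{1-\beta_w}\qquad\text{if }R\lesssim\eps^{-1/q}.
\end{equation}
Throughout, $\eps>0$ is small.

\subsection{Percolation Lower Bound}

We show that deleting each ball of radius $r$ with probability about $\theta_\lambda(r)$ destroys supercriticality. Lemma~\ref{lem:remove} then bounds $\theta_\lambda$ from below, using only subcritical information.

\begin{lemma}\label{lem:dual}
If $\lambda=\lambda_\infty+\eps$, then $\eps\lesssim\int r^{2w}\theta_\lambda(r)\mu(\mathrm dr)$.
\end{lemma}

\begin{proof}
Work in the model truncated at $R$, and fix $h\in(0,1)$. Define the magnetization by
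\[
M(r)=1-\E\big[(1-h)^{|\C((0,r))|}\big].
\]
It is non-decreasing in $r$ and less than $1$. Let $\sigma=(1-M)\mu_R$. We claim that the model with intensity $\lambda\,\Leb\otimes\sigma$ has $\Gamma_\lambda<\infty$.

For finite $A\subset\X$ and measurable $B\subset\X$, let $Y$ be the number of balls of $A\cup(\eta\setminus B)$ that are connected to $A$ in this configuration, including those of $A$. Put $\Phi(A,B)=\E(1-h)^Y$, so that $0<\Phi(A,B)\le(1-h)^{|A|}$. Adding a ball $z$ to $A$ increases $Y$ by at most $|\C(z)|$. So the FKG inequality gives
\begin{equation}\label{eq:papangelou}
1-M(r_z)\le\frac{\Phi(A\cup\{z\},B)}{\Phi(A,B)}\le1 .
\end{equation}

Let $\eta'$ be a Poisson process with intensity $\lambda\,\Leb\otimes\sigma$. Explore the cluster of a ball $x$ in $\eta'$ by setting $A_0=\{x\}$, $B_0=\emptyset$, and
\[
B_{k+1}=\Nb(A_k),\qquad A_{k+1}=\{x\}\cup(\eta'\cap B_{k+1}).
\]
Condition on the first $k$ steps, and let $\pi$ be distributed as the original process $\eta$ restricted to $B_{k+1}\setminus B_k$. Every ball of $\pi$ meets a ball of $A_k$, so $\Phi(A_k\cup\pi,B_{k+1})/\Phi(A_k,B_k)$ is a probability density with respect to the law of $\pi$.

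We use the following theorem of Preston \cite[Theorem~1.1]{GK}. Suppose that a point process has a positive density with respect to a finite Poisson process, and that adding a point $z$ always multiplies the density by at least $p(z)$. Then it stochastically dominates the $p$-thinning of that Poisson process. By \eqref{eq:papangelou}, our tilted process thus dominates $\eta'\cap(B_{k+1}\setminus B_k)$. Since $1/\Phi(\cdot,B_{k+1})$ is increasing, and its mean under the tilted law is $1/\Phi(A_k,B_k)$, the sequence $1/\Phi(A_k,B_k)$ is a supermartingale. Hence
\[
\E\big[(1-h)^{-|A_k|}\big]\le\frac1{1-M(R)}\qquad\text{for all $k$ and all $r_x\le R$}.
\]
The expected cluster sizes in $\eta'$ are therefore uniformly bounded, and Schur's test proves the claim.

Apply Lemma~\ref{lem:remove} with $g=M$ on $[1,R]$ and $g=1$ elsewhere. If $I$ is small, then $\eps\le\lambda_\sigma-\lambda_\infty\lesssim I$, and otherwise $\eps\lesssim I$ is trivial. As $h\downarrow0$, $M(r)$ decreases to a limit that is at most $\theta_\lambda(r)$. We let $h\downarrow0$ and then $R\to\infty$.
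\end{proof}

\begin{proposition}\label{prop:lower}
If $\lambda=\lambda_\infty+\eps$, then $\theta_\lambda\gtrsim\eps^{\beta_w}$. In particular $\lambda_c=\lambda_\infty$.
\end{proposition}

\begin{proof}
Obtain the process at intensity $\lambda$ by sprinkling the process at intensity $\lambda_\infty-\eps$. Before sprinkling, the cluster $A$ of a given ball is finite. If it becomes infinite, then some sprinkled ball in $\Nb(A)$ is connected to infinity by balls outside $\Nb(A)$. Therefore
\begin{equation}\label{eq:Theta}
\theta_\lambda(r)\le2\eps\int T_{\lambda_\infty-\eps}(r,s)\theta_\lambda(s)\mu(\mathrm ds)\lesssim W_\eps(r)\,\Theta,\qquad\text{where }\Theta:=\int W_\eps(s)\theta_\lambda(s)\mu(\mathrm ds).
\end{equation}
Let $R=C\eps^{-1/q}$ with $C$ large. The radii above $R$ contribute $\lesssim R^{-q}$ to the integral in Lemma~\ref{lem:dual}, and this can be absorbed into the left hand side. By \eqref{eq:Wsmall}, \eqref{eq:Theta} and \eqref{eq:third}, we get $\eps\lesssim\Theta\,\eps^{1-\beta_w}$.

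It remains to show that $\Theta\lesssim\theta_\lambda$. Using \eqref{eq:Theta} for $s>r_0$ gives
\[
\Theta\le C\theta_\lambda(r_0)+C\Theta\int_{r_0}^\infty s^{2d}\mu(\mathrm ds).
\]
So $\Theta\lesssim\theta_\lambda(r_0)$ for a large fixed $r_0$. The ball $(0,r_0)$ is contained in a ball of $\eta$ with probability $\gtrsim1$, so the FKG inequality gives $\theta_\lambda(r_0)\lesssim\theta_\lambda$.
\end{proof}

\subsection{Percolation Upper Bound}

We use one lemma for each side of the threshold. Let $\mathcal H_R$ be the event that $\C(o)$ contains a ball of radius greater than $R$.

\begin{lemma}\label{lem:hit}
If $\alpha\le3d-12$, then $\p_\lambda(\mathcal H_R)\le R^{-w_*+o(1)}$ as $R\to\infty$, uniformly in $\lambda\le\lambda_c+\Delta_R/2$.
\end{lemma}

\begin{proof}
Put $\eps=\Delta_R$. By monotonicity we may take $\lambda=\lambda_c+\eps/2$. By \eqref{eq:sprinkle}, \eqref{eq:T} and \eqref{eq:adm},
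\[
T_{\lambda,R}(r,1)\le T_{\lambda_c-\eps}(r,1)+2\eps\int T_{\lambda_c-\eps}(r,s)T_{\lambda,R}(s,1)\mu(\mathrm ds)\lesssim\eps^{-1}W_\eps(r).
\]
Considering the first ball of radius greater than $R$ on a path from $o$, we get
\[
\p_\lambda(\mathcal H_R)\le\lambda\int_R^\infty T_{\lambda,R}(r,1)\mu(\mathrm dr)\lesssim R^{w-\alpha}/\Delta_R+R^{d-\alpha}.
\]
Now use Proposition~\ref{prop:w}, note that $d-\alpha\le-w_*$, and let $w\downarrow w_*$.
\end{proof}

\begin{lemma}\label{lem:entropy}
If the event $\mathcal B$ is determined by $\C(o)$ and $|\lambda-\lambda_c|\le\eps$, then $\p_\lambda(\mathcal B)\le2\,\p_{\lambda_c-\eps}(\mathcal B)+C\eps$.
\end{lemma}

\begin{proof}
Put $\lambda'=\lambda_c-\eps$, $k=|\C(o)|-1$ and $m=\nu(\Nb(\C(o)))$. By \eqref{eq:clusterlaw}, the likelihood ratio of $\p_\lambda$ to $\p_{\lambda'}$ on finite clusters is $\Lambda=(\lambda/\lambda')^ke^{-(\lambda-\lambda')m}$. Mecke's formula gives $\E_{\lambda'}k=\lambda'\E_{\lambda'}m$, and this is $\lesssim1/\eps$. Hence
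\[
\E_{\lambda'}\log\Lambda=\big(\lambda'\log(\lambda/\lambda')-(\lambda-\lambda')\big)\E_{\lambda'}m\ge-C\eps .
\]
Let $p=\p_\lambda(\mathcal B)$ and $p'=\p_{\lambda'}(\mathcal B)$. The inequalities of Jensen and Cauchy--Schwarz give
\[
1-C\eps\le\E_{\lambda'}\sqrt\Lambda\le\sqrt{pp'}+\sqrt{(1-p)(1-p')}\le1-\tfrac12\big(\sqrt p-\sqrt{p'}\big)^2 ,
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:theta}]
The lower bounds are Proposition~\ref{prop:lower}. Lemma~\ref{lem:entropy} gives $\theta_{\lambda_c+\eps}\lesssim\eps$, which completes the case $\alpha>3d-12$.

Let $\alpha\le3d-12$, fix $\zeta>0$, and put $R=\eps^{-1/(q_*+\zeta)}$. Then $\eps\le\Delta_R/2$ for small $\eps$, so the model truncated at $R$ does not percolate at intensity $\lambda_c+\eps$. By Lemma~\ref{lem:hit},
\[
\theta_{\lambda_c+\eps}\le\p_{\lambda_c+\eps}(\mathcal H_R)\le\eps^{w_*/(q_*+\zeta)+o(1)} .
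\]
Since $w_*/q_*=\beta$ and $\zeta$ is arbitrary, this proves the upper bound.
\end{proof}

\section{Cluster Tail and One-Arm Proofs}\label{sec:tail}

Both lower bounds come from the second moment method. Let $\p'$ and $\E'$ refer to the model at intensity $\lambda_c-\eps$ truncated at $R=\eps^{-1/q}$, which is dominated by the critical model. Since $\Delta_R\lesssim\eps$, Lemma~\ref{lem:T} gives
\begin{equation}\label{eq:first}
\E'|\C(o)|\gtrsim1/\eps .
\end{equation}
Summing over the branch point as in \eqref{eq:tree}, and using \eqref{eq:adm}, \eqref{eq:Wsmall} and \eqref{eq:third}, we also have
\begin{equation}\label{eq:second}
\E'|\C(o)|^2\le\int\tau^\circ(o,\mathrm du)\Big(\int\tau^\circ(u,\mathrm dx)\Big)^2\lesssim\eps^{-3}\int_1^Rr^{3w}\mu(\mathrm dr)\lesssim\eps^{-2-\beta_w}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
If $\alpha>3d-12$, then Lemma~\ref{lem:entropy} and Markov's inequality give $\p_{\lambda_c}(|\C(o)|\ge n)\lesssim(\eps n)^{-1}+\eps$, and we take $\eps=n^{-1/2}$.

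If $\alpha\le3d-12$, we use that $\C(o)$ equals its truncated version unless $\mathcal H_R$ occurs. By Lemmas~\ref{lem:hit} and~\ref{lem:T},
\[
\p_{\lambda_c}(|\C(o)|\ge n)\le R^{-w_*+o(1)}+\frac C{n\Delta_R}.
\]
Taking $R=n^{1/(w_*+q_*)}$ gives the upper bound, because $w_*/(w_*+q_*)=\beta/(1+\beta)=1/\delta$.

For the lower bound, \eqref{eq:first} and the Cauchy--Schwarz inequality give
\[
c/\eps\le\E_{\lambda_c}\big[|\C(o)|\wedge n\big]+\Big(\E'|\C(o)|^2\;\p_{\lambda_c}(|\C(o)|\ge n)\Big)^{1/2}.
\]
By the upper bounds just proved, the first term on the right is at most $n^{1/(1+\beta)+o(1)}$, and it is $\lesssim\sqrt n$ if $\alpha>3d-12$. We can therefore make it at most $c/(2\eps)$ with a choice $\eps=n^{-1/(1+\beta)-o(1)}$, respectively $\eps\asymp n^{-1/2}$. Then \eqref{eq:second} gives $\p_{\lambda_c}(|\C(o)|\ge n)\gtrsim\eps^{\beta_w}$, which proves both lower bounds.
\end{proof}

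\begin{proof}[Proof of Theorem~\ref{thm:arm}]
Under $\p'$, the expected number of balls of $\C(o)$ centred within distance $r$ of the origin is $\lesssim r^2$. This follows from \eqref{eq:decay} for paths with at most $r^2$ edges, and from Lemma~\ref{lem:sup} for longer paths. Take $\eps=c/r^2$ with $c$ small. By \eqref{eq:first}, the number of balls of $\C(o)$ centred further away has mean $\gtrsim1/\eps$. By \eqref{eq:second} it is positive with probability $\gtrsim\eps^{\beta_w}$. This proves the lower bound.

For the upper bound fix a small $\zeta>0$. Consider a model truncated at $R$, and suppose that $R+\sqrt{\Gamma_\lambda}\le r^{1-\zeta+o(1)}$. On $\mathcal A_r$ some ball of $\C(o)$ is centred at distance greater than $r-R$. By Mecke's formula and Lemma~\ref{lem:exp}, the probability of this decays faster than any power of $r$. So at such an intensity the original model satisfies
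\[
\p_\lambda(\mathcal A_r)\le\p_\lambda(\mathcal H_R)+o(r^{-2\beta}).
\]

If $\alpha\le3d-12$, we apply this with $\lambda=\lambda_c$ and $R=r^{2(1-\zeta)/q_*}$. Lemma~\ref{lem:hit} gives $\p_{\lambda_c}(\mathcal A_r)\le r^{-2\beta(1-\zeta)+o(1)}$.

If $\alpha>3d-12$, we apply it with $R=r^{1-\zeta}$ and $\lambda=\lambda_c-\eps$, where $\eps=R^{-2}$. By \eqref{eq:T} we have $\p_\lambda(\mathcal H_R)\lesssim\eps^{-1}R^{d-\alpha}\le\eps$. Lemma~\ref{lem:entropy} then gives $\p_{\lambda_c}(\mathcal A_r)\lesssim r^{-2(1-\zeta)}$.

In both cases we conclude by letting $\zeta\downarrow0$.
\end{proof}

\end{document}
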